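\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\allowdisplaybreaks

\title{\bf On the fourth moment of trigonometric sums with polynomial frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a polynomial of degree at least $2$ with integer coefficients, and let
$f(t)=\sum a_n e^{2\pi i P(n)t}$ with arbitrary complex $a_n$. For $P(n)=n^2$, Bourgain
conjectured that $\|f\|_4/\|f\|_2$ is at most a power of $\log N$ if the sum runs over
$n\le N$, and Cilleruelo and C\'ordoba asked whether it is bounded if the sum runs over
$N\le n\le N+N^\gamma$ with $\gamma<1$. Both statements were recently proved for the
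squares. In this paper we prove them for every $P$. In the first case we obtain the bound
$O((\log N)^{1/4})$, and in the second case the bound $O((1-\gamma)^{-1/4})$. For the
cubes, boundedness was known only for $\gamma<2/3$. The proof compares a sieve inequality
with a determinant inequality on the curves $P(x)-P(u)=k$.
\end{abstract}

\section{Introduction}

Let $P\in\Z[X]$ have degree $d\ge2$, write $e(t)=e^{2\pi it}$, and let $\|\cdot\|_q$ be the
norm of $L_q(0,1)$. For a bounded interval $I$, let $K_P(I)$ be the least constant such that
\begin{equation}\label{K}
\int_0^1\Big|\sum_{n\in I}a_ne(P(n)t)\Big|^4dt\le K_P(I)\Big(\sum_{n\in I}|a_n|^2\Big)^2
\end{equation}
for all complex $a_n$. The integral is a weighted count of the solutions of the Diophantine
equation
\begin{equation}\label{dio}
P(x)-P(y)=P(u)-P(w),\qquad x,y,u,w\in I.
\end{equation}
Since the weights are arbitrary, it is not enough to know the total number of solutions:
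one has to show that they cannot accumulate on any subset of $I$.

The case $P(n)=n^2$ goes back to Rudin \cite{ru}. Constant coefficients show that
$K_P([1,N])\gg\log N$ in this case, and Bourgain \cite{bo} conjectured that
\begin{equation}\label{c1}
K_P([1,N])\ll(\log N)^{O(1)}.
\end{equation}
A second conjecture, originating with Cilleruelo and C\'ordoba \cite{cc}, states that
\begin{equation}\label{c2}
K_P([N,N+N^\gamma])\ll_\gamma 1\qquad\text{for every }0<\gamma<1;
\end{equation}
see Conjectures 16 and 19 in Cilleruelo and Granville \cite{cg}. Gabdullin \cite{ga} proved
(\ref{c2}) for $\gamma<(\sqrt5-1)/2$. Very recently both conjectures were confirmed for the
squares. The paper \cite{sharp} proves (\ref{c2}) and the exact order
$K_P([1,N])\asymp\log N$; see also \cite{fourth}. The bound $O((\log N)^2)$ is obtained by a
different method in \cite{const}.

For $d\ge3$ much less is known. Since $x-y$ divides $P(x)-P(y)$, the divisor bound gives
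\begin{equation}\label{div}
K_P([1,N])\le\exp\big(C\log N/\log\log N\big),
\end{equation}
and we know of no better unconditional estimate in the literature for arbitrary
coefficients. (For restricted coefficients see Vasilyev \cite{va}.) For $P(n)=n^3$,
Gabdullin and Konyagin \cite{gk} proved (\ref{c2}) in the range $\gamma<2/3$. The aim of this
paper is to prove (\ref{c1}) and (\ref{c2}) for all polynomials. Throughout, constants
denoted by $C$ and constants implied by $O$, $\ll$, $\asymp$ depend only on $P$.

\begin{theorem}\label{th1}
Let $P\in\Z[X]$ have degree at least $2$. Then for all real $1\le H\le N$ we have
\begin{equation}\label{main}
K_P([N,N+H])\le C\,\frac{\log(2N)}{\log(2N/H)}.
\end{equation}
In particular, $K_P([N,N+N^\gamma])\le C/(1-\gamma)$ for every $0<\gamma<1$.
\end{theorem}

No assumption is made on the critical points of $P$ or on the factorization of $P(x)-P(y)$.
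Combining Theorem \ref{th1} with the Littlewood--Paley inequality, we can pass to unrestricted
sums. Recall that $E\subset\Z$ is a $\Lambda(4)$ set if $\|f\|_4/\|f\|_2$ is bounded over the
nonzero trigonometric polynomials $f$ with frequencies in $E$.

\begin{theorem}\label{th2}
Let $P\in\Z[X]$ have degree at least $2$. Then for every finitely supported sequence
$(a_n)_{n\ge1}$
\begin{equation}\label{weighted}
\Big\|\sum_{n\ge1}a_ne(P(n)t)\Big\|_4^2\le C\sum_{n\ge1}|a_n|^2(\log 2n)^{1/2},
\end{equation}
and consequently $K_P([1,N])\le C\log 2N$. Moreover, for every $0<\gamma<1$ the set
\begin{equation}\label{set}
\bigcup_{j\ge1}\{P(n):\ 2^j\le n\le 2^j+2^{\gamma j}\}
\end{equation}
is a $\Lambda(4)$ set.
\end{theorem}

By the example of the squares, $\log N$ is the best bound that holds for all $P$. For $d\ge3$
one expects $K_P([1,N])$ to be bounded. This stronger statement is not proved here.

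Our last theorem records the arithmetic meaning of these estimates, together with a lower
bound for the $L_1$ norm.

\begin{theorem}\label{th3}
Let $P\in\Z[X]$ have degree at least $2$ and let $\mathcal A\subset\{1,\ldots,N\}$. Then
(\ref{dio}) has $O(|\mathcal A|^2\log 2N)$ solutions in $\mathcal A$, and
$$
|P(\mathcal A)+P(\mathcal A)|\gg|\mathcal A|^2/\log 2N.
$$
For sets $\mathcal A$ of integers in $[N,N+N^\gamma]$, $0<\gamma<1$, the same holds with
$1/(1-\gamma)$ in place of $\log 2N$. Furthermore, every trigonometric polynomial $f$ with
frequencies among $P(1),\ldots,P(N)$ satisfies $\|f\|_1\gg(\log 2N)^{-1/2}\|f\|_2$.
\end{theorem}

Let us describe the method. A solution of (\ref{dio}) can be read in two ways: the pairs
$(x,y)$ and $(u,w)$ give the same difference of values of $P$, and so do the pairs $(x,u)$
and $(y,w)$. From \cite{sharp} we take the plan of attaching a logarithmic weight to each of
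the two readings, in such a way that the sum of the two weights is negative. In \cite{sharp}
the same weight serves for both readings. For a general polynomial we use two weights of
different origin. Both contain a quantity $G(x,y;u,w)$, which is $\log\gcd(x-y,u-w)$ with a
correction at the primes dividing $P'(x)P'(u)$.

The first reading gives a lower bound for the average of $G$. This is a second moment
argument for divisors, in the tradition of Gallagher's larger sieve \cite{gal} and of
\cite{cc}. The second reading gives an upper bound. Here we use the determinant method of
Bombieri and Pila \cite{bp} and Heath-Brown \cite{hb}, with all primes taken together as in
Salberger \cite{sa}, and with the coefficients encoded as orders of vanishing. The resulting
inequality is close in spirit to that of Mumford \cite{mu}. The new point is a choice of $G$
for which the main terms of the two bounds agree exactly, whatever the ramification of $P$.
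What remains is the term $(1-1/d)^2\log(N/|x-y|)$, and this produces the denominator in
(\ref{main}).

\section{Proofs}

\subsection{Proof of Theorem \ref{th1}}

Replacing $P$ by $-P$ if necessary, we may suppose that its leading coefficient $c$ is
positive. Then $c^{d-1}P(n)=\widetilde P(cn)$ with a monic $\widetilde P\in\Z[X]$, whence
$K_P([N,N+H])\le K_{\widetilde P}([cN,cN+cH])$. So we assume in this subsection that $P$ is
monic.

Fix a prime $p$, and let $v=v_p$ be the valuation of an algebraic closure of $\Q_p$,
normalized by $v(p)=1$. For $x\in\Z_p$ write
\begin{equation}\label{taylor}
P(x+T)-P(x)=\sum_{j=1}^dc_j(x)T^j,\qquad
\sigma_x(\rho)=\min_{1\le j\le d}\big(v(c_j(x))+j\rho\big)\quad(\rho\ge0).
\end{equation}
Since $c_j(x)\in\Z_p$ and $c_d(x)=1$, the function $\sigma_x$ is an increasing piecewise linear
bijection of $[0,\infty)$. Let $\rho_x$ be its inverse. It has finitely many corners, all
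rational, it takes rational values at rational points, and its slopes belong to
$\{1,1/2,\ldots,1/d\}$. For $x\ne y$ in $\Z_p$ put
$$
\tau(x,y)=\sigma_x(v(x-y)),\qquad
\varphi_{x,y}(s)=\begin{cases}\rho_x'(s)&\text{if }0\le s\le\tau(x,y),\\
0&\text{if }s>\tau(x,y).\end{cases}
$$
The values of $\varphi_{x,y}$ at the corners play no role. We also set $\tau(x,x)=\infty$.

\begin{lemma}\label{l1}
Let $x,y\in\Z_p$, $x\ne y$.
\begin{itemize}
\item[(i)] We have $\sigma_x=\sigma_y$ on $[0,v(x-y)]$. Hence $\tau(x,y)=\tau(y,x)$, and
$\rho_x=\rho_y$ on $[0,\tau(x,y)]$. For each $s\ge0$ the condition $\tau(\cdot,\cdot)\ge s$
defines an equivalence relation on $\Z_p$.
\item[(ii)] We have $\tau(x,y)\le v(P(x)-P(y))$, with equality if $v(x-y)>v(P'(x))$.
\item[(iii)] We have $\int_0^\infty\varphi_{x,y}(s)\,ds=v(x-y)$. If $P'(x)\neq0$, then
$\int_0^\infty(1-\rho_x'(s))\,ds=v(P'(x))$.
\end{itemize}
\end{lemma}

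\noindent{\bf Proof.} From $c_j(y)=\sum_{i\ge j}\binom ijc_i(x)(y-x)^{i-j}$ we get
$\sigma_y(\rho)\ge\sigma_x(\rho)$ for $\rho\le v(x-y)$, and equality follows by symmetry. Now
$\tau(x,y)\ge s$ means $v(x-y)\ge\rho_x(s)$, and it implies $\rho_y(s)=\rho_x(s)$. So
transitivity follows from the ultrametric inequality, and (i) is proved.

For (ii) put $T=y-x$ in (\ref{taylor}). If $v(T)>v(P'(x))$, then the linear term has strictly
smaller valuation than all the others. The first integral in (iii) equals
$\rho_x(\tau(x,y))=v(x-y)$. The second one equals $\lim_{s\to\infty}(s-\rho_x(s))$, and
$\sigma_x(\rho)=v(P'(x))+\rho$ for large $\rho$. \hfill$\square$

\bigskip
For $x\ne y$ and $u\ne w$ in $\Z_p$ define
$$
g_p(x,y;u,w)=\int_0^\infty\varphi_{x,y}(s)\varphi_{u,w}(s)\,ds .
$$
By Lemma \ref{l1} we have $0\le g_p\le\min(v(x-y),v(u-w))$. So for rational integers
$x\neq y$, $u\neq w$ the sum
$$
G(x,y;u,w)=\sum_pg_p(x,y;u,w)\log p
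$$
has only finitely many nonzero terms. We begin with the lower bound for the averages of $G$.
If $P(x)-P(y)=P(u)-P(w)=k\ne0$, put
\begin{equation}\label{A}
A(x,y;u,w)=G(x,y;u,w)-\frac1d\log|(x-y)(u-w)|+\frac1{d^2}\log|k|.
\end{equation}

\begin{lemma}\label{l2}
Let $k\ne0$, let $(x_i,y_i)$ be finitely many pairs of integers with $P(x_i)-P(y_i)=k$, and let
$\lambda_i\ge0$. Then
$$
\sum_{i\ne j}\lambda_i\lambda_jA(x_i,y_i;x_j,y_j)\ge-\log|k|\sum_i\lambda_i^2 .
$$
\end{lemma}

\noindent{\bf Proof.} Take the disjoint union of the intervals $[0,v_p(k)]$ over all primes
$p$, and give the $p$-th interval the measure $\log p\,ds$. The total measure is $\log|k|$. Let
$h_i$ be the function on this space which equals $\varphi_{x_i,y_i}-1/d$ on each interval, where
$\varphi$ is formed with the corresponding prime. By Lemma \ref{l1}(ii), $\varphi_{x_i,y_i}$
vanishes outside $[0,v_p(k)]$. Therefore Lemma \ref{l1}(iii) gives
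$\int h_ih_j=A(x_i,y_i;x_j,y_j)$. Since $|h_i|\le1$, we have $\int h_i^2\le\log|k|$, and the
lemma follows from $\int(\sum_i\lambda_ih_i)^2\ge0$. \hfill$\square$

\bigskip
The next lemma shows that the same numbers $g_p$ measure the divisibility of determinants.

\begin{lemma}\label{l3}
Let $k\in\Z$ and let $(x_i,u_i)\in\Z_p^2$, $1\le i\le r$, satisfy $P(x_i)-P(u_i)=k$ and
$P'(x_i)P'(u_i)\ne0$. Assume that the $x_i$ are distinct and that the $u_i$ are distinct. Then
for all $F_1,\ldots,F_r\in\Z[X,U]$
$$
v\big(\det(F_j(x_i,u_i))_{i,j}\big)\ge\sum_{i<j}g_p(x_i,x_j;u_i,u_j)
-\sum_iv\big(P'(x_i)P'(u_i)\big).
$$
\end{lemma}

\noindent{\bf Proof.} Let $\OO$ be the valuation ring of the algebraic closure of $\Q_p$ and
$\mathfrak m$ its maximal ideal. For $s\ge0$ call $i$ and $j$ equivalent at level $s$ if
$\tau(x_i,x_j)\ge s$ and $\tau(u_i,u_j)\ge s$. At level $0$ there is one class, and the
partition into classes becomes finer as $s$ grows.

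Let $s$ be rational and let $J$ be a class at level $s$. Pick $o\in J$ and
$\alpha,\beta\in\OO$ with $v(\alpha)=\rho_{x_o}(s)$, $v(\beta)=\rho_{u_o}(s)$. The vectors
$$
\mathbf x=\Big(\frac{x_i-x_o}{\alpha}\Big)_{i\in J},\qquad
\mathbf u=\Big(\frac{u_i-u_o}{\beta}\Big)_{i\in J}
$$
belong to $\OO^J$, which we regard as a ring under coordinatewise multiplication. Put
$$
R_{s,J}=\OO[\mathbf x,\mathbf u],\qquad R_s=\bigoplus_JR_{s,J}\subset\OO^r .
$$
By Lemma \ref{l1}(i), $R_{s,J}$ does not depend on the choice of $o,\alpha,\beta$. It is a
finitely generated $\OO$-module, because $\mathbf x$ and $\mathbf u$ satisfy monic equations
of degree $|J|$. Moreover $R_s\subset R_{s'}$ for $s\le s'$: on a class of level $s'$, the
generators of level $s$ are linear polynomials over $\OO$ in those of level $s'$.

Let $\delta(s)$ be the infimum of the valuations of the $r\times r$ determinants with columns
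in $R_s$. Then $\delta$ is nonnegative and nonincreasing, and the determinant in the lemma has
valuation at least $\delta(0)$.

The corners of the functions $\rho_{x_i},\rho_{u_i}$ and the numbers $\tau(x_i,x_j)$,
$\tau(u_i,u_j)$ cut $(0,\infty)$ into finitely many open intervals. Let $s<s'$ be rational
points of one of them. On this interval the partition is constant. For each class $J$ there
are positive integers $m=m_J$, $n=n_J$ such that $\rho'_{x_i}=1/m$ and $\rho'_{u_i}=1/n$ on the
interval for all $i\in J$. Choose $\kappa\in\OO$ with $v(\kappa)=s$ and put
$$
\mathbf z=\Big(\frac{P(x_i)-P(x_o)}{\kappa}\Big)_{i\in J}
=\Big(\frac{P(u_i)-P(u_o)}{\kappa}\Big)_{i\in J}.
$$
The two expressions agree because all the points satisfy $P(x)-P(u)=k$. By (\ref{taylor}),
$\mathbf z=\sum_jb_j\mathbf x^j$ with $b_j=c_j(x_o)\alpha^j/\kappa\in\OO$. As $s$ is not a
corner, $b_m$ is a unit and the other $b_j$ lie in $\mathfrak m$. Thus, modulo
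$\mathfrak mR_{s,J}$, the vector $\mathbf x^m$ is a unit multiple of $\mathbf z$. The same is
true of $\mathbf u^n$. By Nakayama's lemma, $R_{s,J}$ is generated as an $\OO$-module by
\begin{equation}\label{gen}
\mathbf x^a\mathbf u^b\mathbf z^h,\qquad 0\le a<m,\quad0\le b<n,\quad h\ge0 .
\end{equation}

Choose $\varepsilon\in\OO$ with $v(\varepsilon)=s'-s$. The computation just made, carried out at
level $s'$, shows that $\mathbf z/\varepsilon\in R_{s',J}$. So the vector (\ref{gen}) lies in
$\varepsilon^hR_{s',J}$. Expand a determinant with columns in $R_s$ multilinearly in terms of
the vectors (\ref{gen}), extended by zero outside $J$. A nonzero term contains exactly $|J|$ of
these vectors from each class $J$, with distinct triples $(a,b,h)$. The sum of their exponents
$h$ is at least
$$
\sum_{l=0}^{|J|-1}\Big\lfloor\frac l{mn}\Big\rfloor
\ge\binom{|J|}2\frac1{mn}-|J|\Big(1-\frac1{mn}\Big)
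\ge\binom{|J|}2\frac1{mn}-|J|\Big(2-\frac1m-\frac1n\Big).
$$
Summing over the classes we obtain $\delta(s)\ge\delta(s')+\int_s^{s'}\Phi$, where
$$
\Phi=\sum_{i<j}\varphi_{x_i,x_j}\varphi_{u_i,u_j}
-\sum_i\big((1-\rho'_{x_i})+(1-\rho'_{u_i})\big).
$$
Now let $s$ and $s'$ tend to the ends of their interval, and add the resulting inequalities
over all the intervals. Since $\delta$ is nonincreasing and nonnegative, we get
$\delta(0)\ge\int_0^\infty\Phi$. By Lemma \ref{l1}(iii) this is the assertion.
\hfill$\square$

\bigskip
We can now bound the averages of $G$ from above.

\begin{lemma}\label{l4}
There are $\eta\in(0,1/2)$ and $N_0$, depending only on $P$, with the following property. Let
$N\ge N_0$ and put
\begin{equation}\label{B}
B(x,y;u,w)=\log|x-y|-G(x,y;u,w)-\Big(1-\frac1d\Big)\log N+\log\frac2\eta .
\end{equation}
If $k\ne0$, if $(x_i,u_i)$ are distinct integer points of $[N,(1+\eta)N]^2$ with
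$P(x_i)-P(u_i)=k$, and if $\lambda_i\ge0$, then
$$
\sum_{i\ne j}\lambda_i\lambda_jB(x_i,x_j;u_i,u_j)\ge-C\log N\sum_i\lambda_i^2 .
$$
\end{lemma}

\noindent{\bf Proof.} We may assume that there is at least one point. Take $N_0$ so large that
$P'(x)\ge x^{d-1}$ for $x\ge N_0$. Then the $x_i$ are distinct, the $u_i$ are distinct, and
$|k|\ge N^{d-1}$. By continuity and homogeneity it suffices to treat positive integers
$\lambda_i$. Let $T$ be a large integer, which will tend to infinity, and put
$$
\mu_i=T\lambda_i,\qquad r=\sum_i\mu_i .
$$

\medskip\noindent{\it A nonzero determinant.} Let $\mathcal C$ be the projective closure of the
complex curve $P(X)-P(U)=k$. It is smooth at infinity, since $X^d-U^d$ has distinct linear
factors. An affine singular point can occur only if $k$ is a difference of two critical values
of $P$, which is excluded if $N_0$ is large. So $\mathcal C$ is a smooth, hence irreducible,
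plane curve of degree $d$, and its canonical divisor has degree $d(d-3)$. As $P'(u_i)\ne0$, near
$(x_i,u_i)$ the curve is given by $U=\theta_i(X)$, where $\theta_i$ is a power series in $X-x_i$
with rational coefficients. By the implicit function theorem this series converges near $x_i$
in every completion of $\Q$. For $F\in\mathbb C[X,U]$ and $0\le l<\mu_i$, let $L_{i,l}(F)$ be the
coefficient of $(X-x_i)^l$ in $F(X,\theta_i(X))$.

Put $D=\lceil r/d\rceil+d$. We use two standard facts (see \cite{ha}, Section IV.1 and Exercise
III.5.5). By the Riemann--Roch theorem, an effective divisor of degree $r$ imposes $r$
independent conditions on the sections of a line bundle of degree greater than $r+d(d-3)$ on
$\mathcal C$. Also, every section of $\OO_{\mathcal C}(D)$ is the restriction of a form of
degree $D$. Since $dD>r+d(d-3)$, the $r$ functionals $L_{i,l}$ are linearly independent on the
polynomials of degree at most $D$. Modulo the equation of $\mathcal C$, these polynomials are
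spanned by the monomials $X^aU^b$ with $b<d$ and $a+b\le D$, and there are at most $d$ such
monomials of each degree. Hence we can choose $F_1,\ldots,F_r$ among them so that
\begin{equation}\label{Delta}
\Delta=\det\big(L_{i,l}(F_j)\big)\in\Q\setminus\{0\},\qquad
\sum_j\deg F_j\le\frac{dD(D+1)}2=\frac{r^2}{2d}+O(r).
\end{equation}

\medskip\noindent{\it The lower bound.} Fix a prime $p$. For a large integer $\nu$ and
$0\le l<\mu_i$ put $x_{i,l}=x_i+lp^\nu$ and $u_{i,l}=\theta_i(x_{i,l})\in\Z_p$. These $r$ points
lie on the curve. Let $\Delta_\nu=\det(F_j(x_{i,l},u_{i,l}))$. Taking divided differences within
each group of rows with the same $i$, we see that
\begin{equation}\label{limit}
\Delta_\nu\Big/\prod_i\prod_{l<l'}(x_{i,l'}-x_{i,l})\longrightarrow\Delta
\quad\text{in }\Q_p\quad\text{as }\nu\to\infty .
\end{equation}
For large $\nu$, the valuations of $P'(x_{i,l})$ and $P'(u_{i,l})$ are those of $P'(x_i)$ and
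$P'(u_i)$. By Lemma \ref{l1}(i), for $i\ne j$ and large $\nu$,
$$
g_p(x_{i,l},x_{j,l'};u_{i,l},u_{j,l'})=g_p(x_i,x_j;u_i,u_j).
$$
Now let $(x,u)$ and $(y,w)$ be two of our points with the same index $i$. For large $\nu$ we have
$P(u)-P(w)=P(x)-P(y)\neq0$, so $u\ne w$, and Lemma \ref{l1}(ii) gives $\tau(x,y)=\tau(u,w)$.
Calling this number $\tau$, we find
$$
g_p(x,y;u,w)=\int_0^\tau\rho_x'\rho_u'
\ge\int_0^\tau\rho_x'-\int_0^\infty(1-\rho_u')=v(x-y)-v(P'(u_i)).
$$
Apply Lemma \ref{l3} to $\Delta_\nu$. The terms $v(x-y)$ cancel against the denominator in
(\ref{limit}), and we get
$$
v_p(\Delta)\ge\sum_{i<j}\mu_i\mu_jg_p(x_i,x_j;u_i,u_j)-\sum_i\binom{\mu_i}2v_p(P'(u_i))
-\sum_i\mu_iv_p\big(P'(x_i)P'(u_i)\big).
$$
Multiplication by $\log p$ and summation over all primes yield
\begin{equation}\label{lower}
\log|\Delta|\ge\sum_{i<j}\mu_i\mu_jG(x_i,x_j;u_i,u_j)-C\log N\sum_i\mu_i^2 .
\end{equation}

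\medskip\noindent{\it The upper bound.} The polynomials $P_N(z)=N^{-d}P(Nz)$ tend to $z^d$
locally uniformly. So for large $N$, $P_N$ is univalent on the disc $|z-1|<1/(2d)$, and the image
of this disc contains a fixed disc centered at $1$. Also $|k|\le C\eta N^d$. Therefore, if
$\eta<1/(2d)$ is small enough and $N_0$ is large enough, the function
$$
\theta(X)=NP_N^{-1}\big(P_N(X/N)-kN^{-d}\big)
$$
is holomorphic near the closed disc $|X-N|\le2\eta N$ and satisfies $|\theta|\le2N$ there. We
have $\theta(x_i)=u_i$, so $\theta_i$ is the Taylor series of $\theta$ at $x_i$. The functions
$f_j(X)=F_j(X,\theta(X))$ are bounded by $(2N)^{\deg F_j}$ on this disc.

Let $t_1,\ldots,t_r$ be the list of the $x_i$, each repeated $\mu_i$ times. Newton's
interpolation formula gives
$$
|\Delta|=\prod_{i<j}|x_i-x_j|^{\mu_i\mu_j}\cdot\big|\det(f_j[t_1,\ldots,t_l])_{l,j}\big|,
$$
where the divided differences satisfy
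$$
|f_j[t_1,\ldots,t_l]|=\bigg|\frac1{2\pi i}\oint_{|\zeta-N|=2\eta N}
\frac{f_j(\zeta)\,d\zeta}{(\zeta-t_1)\cdots(\zeta-t_l)}\bigg|
\le2(2N)^{\deg F_j}(\eta N)^{1-l}.
$$
Expanding the determinant and using (\ref{Delta}), we obtain
\begin{equation}\label{upper}
\log|\Delta|\le\sum_{i<j}\mu_i\mu_j\log|x_i-x_j|+\frac{r^2}{2d}\log(2N)
-\frac{r^2}2\log(\eta N)+O(r\log(rN)).
\end{equation}

Compare (\ref{lower}) with (\ref{upper}), divide by $T^2/2$ and let $T\to\infty$. With
$L=(1-1/d)\log N-\log(2/\eta)$ this gives
$$
\sum_{i\ne j}\lambda_i\lambda_j\big(\log|x_i-x_j|-G(x_i,x_j;u_i,u_j)\big)
\ge L\Big(\sum_i\lambda_i\Big)^2-C\log N\sum_i\lambda_i^2 .
$$
For large $N_0$ we have $L\ge0$, and the lemma follows. \hfill$\square$

\bigskip
We now complete the proof of Theorem \ref{th1}. Suppose first that $N\ge N_0$ and
$H\le\eta N$, and put $I=[N,N+H]$. The integral in (\ref{K}) equals
$\sum a_x\overline{a_y}\,\overline{a_u}a_w$, summed over the solutions of (\ref{dio}). So we may
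assume that $a_n\ge0$ and $\sum a_n^2=1$. Since $P$ is injective on $I$, the solutions with $x=y$
or $x=u$ contribute at most $2$. Let $\mathcal S$ be the set of the other solutions.

Group the elements of $\mathcal S$ according to $k=P(x)-P(y)\neq0$, and apply Lemma \ref{l2} to
the pairs $(x,y)$ with the weights $a_xa_y$. We have $\log|k|\ll\log N$, and the squares of the
weights, summed over all $k$, add up to at most $1$. Hence
\begin{equation}\label{sumA}
\sum_{\mathcal S}a_xa_ya_ua_w\,A(x,y;u,w)\ge-C\log N .
\end{equation}
Next group the elements of $\mathcal S$ according to $P(x)-P(u)=P(y)-P(w)\ne0$. Then $(x,u)$ and
$(y,w)$ run over the ordered pairs of distinct points of one curve, and Lemma \ref{l4} with the
weights $a_xa_u$ gives
\begin{equation}\label{sumB}
\sum_{\mathcal S}a_xa_ya_ua_w\,B(x,y;u,w)\ge-C\log N .
\end{equation}
On $\mathcal S$ the mean value theorem gives
$|P(x)-P(y)|\asymp N^{d-1}|x-y|\asymp N^{d-1}|u-w|$. When we add (\ref{A}) and (\ref{B}), the
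quantity $G$ disappears, and
\begin{align*}
A+B&=\Big(1-\frac2d+\frac1{d^2}\Big)\log|x-y|
+\Big(\frac{d-1}{d^2}-\frac{d-1}d\Big)\log N+O(1)\\
&=-\Big(1-\frac1d\Big)^2\log\frac N{|x-y|}+O(1)\ \le\ -\frac14\log\frac NH+O(1).
\end{align*}
Thus there is $\eta_1\in(0,\eta]$, depending only on $P$, such that
$A+B\le-\frac18\log(2N/H)$ on $\mathcal S$ whenever $H\le\eta_1N$. In this case (\ref{sumA}) and
(\ref{sumB}) imply
$$
\sum_{\mathcal S}a_xa_ya_ua_w\ll\frac{\log N}{\log(2N/H)},
$$
which proves (\ref{main}).

If $N$ is large and $\eta_1N<H\le N$, we split $I$ into $O(1)$ intervals of length at most
$\eta_1N$ and use Minkowski's inequality. For bounded $N$ the estimate (\ref{main}) is trivial.
The last statement of the theorem follows from $\log(2N^{1-\gamma})\ge(1-\gamma)\log(2N)$.
\hfill$\square$

\subsection{Proof of Theorem \ref{th2}}

We may assume that the leading coefficient of $P$ is positive. Choose $j_0$ so large that for
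$j\ge j_0$ the set
$$
I_j=\{n\ge1:\ 2^j\le P(n)<2^{j+1}\}
$$
is nonempty and contained in $[M_j,2M_j]$, where $M_j=\min I_j$. Only $O(1)$ positive integers
lie outside these sets, and their contribution to the sum in (\ref{weighted}) is
$O((\sum|a_n|^2)^{1/2})$ uniformly in $t$. Put $f_j(t)=\sum_{n\in I_j}a_ne(P(n)t)$. The
Littlewood--Paley inequality for dyadic blocks (see Zygmund \cite[Chapter XV]{zy}) and
Minkowski's inequality give
\begin{equation}\label{LP}
\Big\|\sum_{j\ge j_0}f_j\Big\|_4^2\ll\Big\|\sum_{j\ge j_0}|f_j|^2\Big\|_2
\le\sum_{j\ge j_0}\|f_j\|_4^2 .
\end{equation}
By Theorem \ref{th1} with $N=H=M_j$ we have
$\|f_j\|_4^2\ll(\log2M_j)^{1/2}\sum_{n\in I_j}|a_n|^2$, and (\ref{weighted}) follows.

Now let $f$ have its frequencies in the set (\ref{set}). Represent each frequency by a single
admissible $n$, so that $\|f\|_2^2=\sum|a_n|^2$. Each $I_j$ with $j\ge j_0$ meets at most three of
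the intervals $[2^i,2^i+2^{\gamma i}]$. Hence Theorem \ref{th1} gives
$\|f_j\|_4^2\ll(1-\gamma)^{-1/2}\sum_{n\in I_j}|a_n|^2$, and (\ref{LP}) shows that
$\|f\|_4\ll(1-\gamma)^{-1/4}\|f\|_2$. \hfill$\square$

\subsection{Proof of Theorem \ref{th3}}

Let $a_n$ be the indicator of $\mathcal A$. Then the integral in (\ref{K}) is the number of
solutions of (\ref{dio}) in $\mathcal A$, so the two bounds for this number follow from Theorems
\ref{th2} and \ref{th1}. If $R(m)$ denotes the number of pairs $(x,w)\in\mathcal A^2$ with
$P(x)+P(w)=m$, the number of solutions is $\sum_mR(m)^2$. The Cauchy--Schwarz inequality gives
$$
|\mathcal A|^4=\Big(\sum_mR(m)\Big)^2\le|P(\mathcal A)+P(\mathcal A)|\sum_mR(m)^2,
$$
which proves the bounds for the sumset. Finally, let $f$ be as in the theorem. Representing each
frequency by a single $n\le N$, we get $\|f\|_4^2\ll(\log2N)^{1/2}\|f\|_2^2$ from Theorem
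\ref{th2}. H\"older's inequality $\|f\|_2^3\le\|f\|_1\|f\|_4^2$ now gives the last assertion.
\hfill$\square$

\begin{thebibliography}{99}

\bibitem{bp} E. Bombieri and J. Pila, The number of integral points on arcs and ovals.
{\it Duke Math. J.} 59 (1989), 337--357.

\bibitem{bo} J. Bourgain, On $\Lambda(p)$-subsets of squares. {\it Israel J. Math.} 67 (1989),
291--311.

\bibitem{cc} J. Cilleruelo and A. C\'ordoba, Trigonometric polynomials and lattice points.
{\it Proc. Amer. Math. Soc.} 115 (1992), 899--905.

\bibitem{cg} J. Cilleruelo and A. Granville, Lattice points on circles, squares in arithmetic
progressions and sumsets of squares. In: {\it Additive Combinatorics}, CRM Proc. Lecture Notes
43, Amer. Math. Soc., 2007; arXiv:math/0608109.

\bibitem{ga} M. R. Gabdullin, Trigonometric polynomials with frequencies in the set of squares
and divisors in a short interval. arXiv:2205.13611.

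\bibitem{gk} M. R. Gabdullin and S. V. Konyagin, Trigonometric polynomials with frequencies in
the set of cubes. {\it Math. Notes} 115 (2024).

\bibitem{gal} P. X. Gallagher, A larger sieve. {\it Acta Arith.} 18 (1971), 77--81.

\bibitem{ha} R. Hartshorne, {\it Algebraic Geometry}. Springer, 1977.

\bibitem{hb} D. R. Heath-Brown, The density of rational points on curves and surfaces.
{\it Ann. of Math.} 155 (2002), 553--595.

\bibitem{mu} D. Mumford, A remark on Mordell's conjecture. {\it Amer. J. Math.} 87 (1965),
1007--1016.

\bibitem{ru} W. Rudin, Trigonometric series with gaps. {\it J. Math. Mech.} 9 (1960), 203--227.

\bibitem{sa} P. Salberger, Counting rational points on projective varieties.
{\it Proc. London Math. Soc.} 126 (2023).

\bibitem{va} I. Vasilyev, Norm bounds on Fourier series with polynomial spectra and constrained
coefficients. arXiv:2608.19132.

\bibitem{zy} A. Zygmund, {\it Trigonometric Series}, Vols. I, II, third edition. Cambridge
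University Press, 2002.

\bibitem{sharp} Sharp $\Lambda(4)$ for squares. Preprint, 2026, arXiv:2612.12411.

\bibitem{const} The $\Lambda(4)$ constant of the squares. Preprint, 2026, arXiv:2612.14190.

\bibitem{fourth} Fourth moments of trigonometric polynomials with square frequencies. Preprint,
2026, arXiv:2612.14403.

\end{thebibliography}

\end{document}
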